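\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Pol}{\operatorname{Pol}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[1]{\langle #1\rangle}

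\title[Stability and $K$-theory for the $q$-commutation relations]{Stability of the $q$-commutation relations and $K$-theory of $q$-Gaussian $\mathrm{C}^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of J{\o}rgensen, Schmitt and Werner that the commutation relations twisted by a self-adjoint Yang--Baxter operator of norm less than one have the Cuntz--Toeplitz algebra as their universal $\mathrm{C}^*$-algebra. We also show that $q$-Gaussian $\mathrm{C}^*$-algebras have the $K$-theory of $\C$, and hence are projectionless, for all $q\in(-1,1)$. Both results rest on a rapid decay inequality comparing an arbitrary representation with the Fock representation.
\end{abstract}

\maketitle

\section{Introduction}

For $q=0$, the relations $a_i^*a_j=\delta_{ij}1+q\,a_ja_i^*$ describe $d$ isometries with orthogonal ranges, whose universal $\mathrm{C}^*$-algebra is the Cuntz--Toeplitz algebra $\cT_d$. Bo\.zejko and Speicher constructed a Fock representation of these relations for all $q\in(-1,1)$, and also of the more general relations in which a Yang--Baxter operator $T$ takes the place of $q$ \cite{BS91,BS94}. J{\o}rgensen, Schmitt and Werner proved that the universal $\mathrm{C}^*$-algebra is still $\cT_d$ if $|q|<\sqrt2-1$, or $\norm T<\sqrt2-1$ \cite{JSW94,JSW95}. Their stability conjecture asserts that $\norm T<1$ suffices; see also the introduction of \cite{KOPWY}. For scalar $q$, the image of the Fock representation was identified with $\cT_d$ by Dykema and Nica for $|q|<0.44$ \cite{DN93}. Kennedy and Nica showed that it is always exact \cite{KN11}, and Kuzmin showed that it is always isomorphic to $\cT_d$ \cite{Kuz23}. This leaves the case of general $T$ and, already for scalar $q$, the faithfulness of the Fock representation, which was known at the algebraic level \cite{JPS01}.

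The operators $a_i+a_i^*$ on the Fock space generate the $q$-Gaussian $\mathrm{C}^*$-algebra. Amrutam, Jekel and Wasilewski recently proved that it is simple and has a unique trace \cite{AJW26}. It is now known to be selfless, so it has strict comparison and stable rank one \cite{KP26,KLW26}. The remaining part of its Elliott invariant is the $K$-theory. This is that of $\C$ when $q=0$ (see \cite{Ger96}), and hence, by free transport \cite{GS14}, when $|q|$ is small in terms of $d$. As far as we know, for general $q$ it has been open even whether there are nontrivial projections.

This paper settles both problems. Our use of rapid decay resembles that of \cite{AJW26}: along an iteration whose degree grows slowly, exponential decay in a weak norm survives the polynomial loss in a rapid decay inequality. There the weak norm is the $L^2$-norm and the strong norm is the Fock norm. Here the Fock norm becomes the weak one, and the strong one is the universal norm. We first fix the terminology.

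\begin{definition}[See \cite{BS94,JSW95}]
Let $H=\C^d$ with $2\le d<\infty$. On $H^{\otimes n}$, write $T_i$ for an operator $T\in B(H\otimes H)$ acting on the legs $i,i+1$. We call $T$ a \emph{twist} if $T=T^*$, $\norm T<1$ and $T_1T_2T_1=T_2T_1T_2$. The \emph{Wick algebra} $\Pol(T)$ is the unital $*$-algebra with generators $a_1,\dots,a_d$ and relations
\[
a_i^*a_j=\delta_{ij}1+\sum_{k,l}\ip{T(e_j\otimes e_l),e_i\otimes e_k}\,a_ka_l^*.
\]
We call its elements polynomials, and denote its enveloping $\mathrm{C}^*$-algebra by $\cW(T)$.
\end{definition}

A representation on a Hilbert space $\cK$ amounts to a bounded row operator $a\colon H\otimes\cK\to\cK$, $e_i\otimes\zeta\mapsto a_i\zeta$, with
\begin{equation}\label{eq:rel}
a^*a=1+(1\otimes a)\,T_1\,(1\otimes a^*).
\end{equation}
In particular $\norm a^2\le(1-\norm T)^{-1}$, so $\cW(T)$ exists.

\begin{definition}[See \cite{BS94}]
For a permutation $\sigma$ of $n$ letters, let $T_\sigma$ be the product of the $T_i$ along any reduced word for $\sigma$. The operator $P_n=\sum_\sigma T_\sigma$ is positive and invertible \cite{BS94}. Let $F_n$ be $H^{\otimes n}$ with the inner product $\ip{P_n\,\cdot\,,\cdot}$, let $F_0=\C\Omega$, and let $\cF=\bigoplus_nF_n$. The \emph{Fock representation} $\pi_\cF$ is given by $a_i\xi=e_i\otimes\xi$.

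If $T(e_i\otimes e_j)=q_{ij}\,e_j\otimes e_i$ with $q_{ij}=q_{ji}\in(-1,1)$, the operators $x_i=a_i+a_i^*$ on $\cF$ generate the unital \emph{mixed $q$-Gaussian $\mathrm{C}^*$-algebra}. The vacuum state $\tau$ is a faithful trace on it \cite{BS94}. The $q$-Gaussian algebra is the case $q_{ij}=q$.
\end{definition}

Our first result is the rapid decay inequality.

\begin{introtheorem}\label{thm:RD}
For every twist $T$ there is a constant $C$ with the following property. If $B$ is a unital $\mathrm{C}^*$-algebra and $z\in\Pol(T)\odot B$ has degree at most $D$, then
\begin{equation}\label{eq:RD}
\norm z_{\cW(T)\otimes_{\max}B}\le C(D+1)^2\norm{(\pi_\cF\otimes\id)(z)}_{\min}.
\end{equation}
Consequently, $\pi_\cF$ is faithful on $\cW(T)$, and $\cW(T)$ is nuclear.
\end{introtheorem}

The inequality is a relative of those of Bo\.zejko \cite{Boz99} and of the estimates behind the complete metric approximation property for $q$-Gaussians \cite{Avs11,Was21}, which concern the Fock representation alone. Removing a polynomial factor by taking powers is a standard device; see e.g.\ \cite[\S3]{HKR25}. From now on we view $\cW(T)$ inside $B(\cF)$, and write $\K$ for the compact operators.

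\begin{introtheorem}\label{thm:PI}
For every twist $T$, the algebra $\cW(T)$ contains isometries $v_1,\dots,v_d$ such that $1-\sum_iv_iv_i^*$ is the projection $P_\Omega$ onto $\C\Omega$. It contains $\K$, and $\cW(T)/\K$ is simple and purely infinite.
\end{introtheorem}

The proof loosely resembles the averaging argument of \cite{AJW26}. We average, obtain decay of matrix coefficients from a strict contraction, and upgrade this to norm decay using the estimates behind Theorem \ref{thm:RD}.

\begin{introtheorem}\label{thm:KK}
Let $B$ be either $\cW(T)$ for a twist $T$, or a mixed $q$-Gaussian $\mathrm{C}^*$-algebra with finitely many generators. Then the unit map $\C\to B$ is a $KK$-equivalence.
\end{introtheorem}

Here we construct an explicit homotopy, modeled on Pimsner's argument for Toeplitz algebras \cite{Pim97}. It deforms the inner product of $\cF$, and for scalar $q$ the deformed spaces are Fock spaces of type B in the sense of Bo\.zejko, Ejsmont and Hasebe \cite{BEH15}. We only need to check the relations \eqref{eq:rel} along the homotopy, because Theorem \ref{thm:RD} then makes it continuous on the Gaussian subalgebra.

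The two main results follow quickly from these theorems, so we deduce them here. For the first, we appeal to classification, as Kuzmin did for the Fock image with scalar $q$.

\begin{introtheorem}\label{thm:JSW}
For every twist $T$, we have $\cW(T)\cong\cT_d$.
\end{introtheorem}

\begin{proof}
Write $\cW=\cW(T)$. By Theorem \ref{thm:KK}, $\cW$ satisfies the UCT, $K_0(\cW)=\Z[1]$ and $K_1(\cW)=0$. Since $[P_\Omega]=(1-d)[1]$, the six-term sequence shows that $K_0(\cW/\K)=\Z/(d-1)$, generated by the unit, and that $K_1(\cW/\K)=0$. By Theorems \ref{thm:RD} and \ref{thm:PI}, $\cW/\K$ is a unital Kirchberg algebra, and it satisfies the UCT because $\cW$ and $\K$ do. Such algebras are classified by $(K_0,[1],K_1)$ according to the Kirchberg--Phillips theorem \cite{Phi00}. Thus $\cW/\K\cong\cO_d$.

Let $s_1,\dots,s_d$ be Cuntz isometries generating $\cW/\K$, and let $\dot v_i$ be the image of $v_i$. The unitary $\sum_is_i\dot v_i^*$ has Fredholm index zero, since $K_1(\cW/\K)=0$. It therefore lifts to a unitary $U\in\cW$. The isometries $V_i=Uv_i$ lift the $s_i$, so $\cW=\mathrm{C}^*(V_1,\dots,V_d)+\K$, and $1-\sum_iV_iV_i^*$ is a projection of rank one. By the Wold decomposition \cite{Pop89}, the tuple $V$ is the direct sum of the Fock representation of $\cT_d$ and a possibly zero representation of $\cO_d$. The second summand vanishes on the compact operators in $\cT_d$. Hence, by Voiculescu's theorem \cite{Voi76}, $V$ is unitarily equivalent to a compact perturbation of the first summand. It follows that $\cW\cong\cT_d+\K=\cT_d$.
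\end{proof}

\begin{introtheorem}\label{thm:Gauss}
Let $q\in(-1,1)$ and $d\in\{2,3,\dots\}\cup\{\infty\}$, and let $A$ be the $q$-Gaussian $\mathrm{C}^*$-algebra on $d$ generators. Then $K_0(A)=\Z[1]$ and $K_1(A)=0$. The only projections in $A$ are $0$ and $1$, and the spectrum of every self-adjoint polynomial in $x_1,x_2,\dots$ is an interval. The same holds for mixed $q$-Gaussians with $d<\infty$.
\end{introtheorem}

\begin{proof}
For $d<\infty$ the $K$-groups are given by Theorem \ref{thm:KK}. For $d=\infty$ we pass to the inductive limit. Thus the faithful trace $\tau$ takes integer values on projections, which leaves only $0$ and $1$. A disconnected spectrum would produce another projection.
\end{proof}

\begin{remark}
Together with \cite{AJW26}, this shows that every $q$-Gaussian $\mathrm{C}^*$-algebra with $d\ge2$ has the Elliott invariant of the Jiang--Su algebra. Remark \ref{rem:infinite} gives the analog of Theorem \ref{thm:JSW} for infinitely many generators, and Remark \ref{rem:AW} extends Theorem \ref{thm:KK} to $q$-Araki--Woods algebras.
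\end{remark}

Theorems \ref{thm:RD}, \ref{thm:PI} and \ref{thm:KK} are proved in \S\ref{sec:RD}, \S\ref{sec:PI} and \S\ref{sec:KK} respectively.

\section{Proof of Theorem \ref{thm:RD} on rapid decay}\label{sec:RD}

We will write a polynomial in normal order, bound its coefficients by its Fock norm, and bound its universal norm by its coefficients. We begin with some notation, used for the rest of the paper.

Fix $\theta\in(0,1)$ with $\norm T\le\theta$, and put $C_\theta=\prod_{j\ge1}(1-\theta^j)^{-1}$. The letter $C$ denotes varying constants depending only on $\theta$. Norms and adjoints of operators between tensor products of the $F_n$ refer to the twisted inner products. The \emph{matrix} of such an operator $X$ is the underlying linear map of $H^{\otimes N}$, and $\norm X_e$ is its Euclidean operator norm. The norm of a self-adjoint operator is its spectral radius, so
\begin{equation}\label{eq:euclid}
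\norm X\le\norm X_e\qquad\text{if }X=X^*.
\end{equation}
We think of $T_\sigma$ as rearranging letters. Then $T_\sigma T_{\sigma'}=T_{\sigma\sigma'}$ whenever no pair of letters crosses twice. We use four families of operators.
\begin{itemize}
\item The concatenation $\mu_{i,j}\colon F_i\otimes F_j\to F_{i+j}$, whose matrix is the identity.
\item Its adjoint $\Delta_{i,j}$, with matrix $(P_i\otimes P_j)^{-1}P_{i+j}$. By the coset decomposition of the symmetric group, this is the sum of $T_\sigma$ over all ways of moving $i$ chosen letters to the front, keeping the order within both groups.
\item The braiding $\Psi_{i,j}\colon F_i\otimes F_j\to F_j\otimes F_i$, which is $T_\sigma$ for the exchange of the two blocks. For example, $\Psi_{1,n}=T_n\cdots T_1$.
\item The operator $S_j=(-1)^jT_\sigma$ on $F_j$, where $\sigma$ reverses the letters.
\end{itemize}
These are the structure maps of a braided Hopf algebra (compare \cite{Ros98}), and we verify the identities we need directly. The braid relation gives \emph{naturality}: $\Psi_{i,j}(X\otimes Y)=(Y\otimes X)\Psi_{i,j}$ whenever the matrices $X,Y$ are polynomials in the $T_l$.

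\begin{lemma}\label{lem:basic}
We have $\norm{\mu_{i,j}}^2\le C_\theta$, $\Psi_{i,j}^*=\Psi_{j,i}$, $\norm{\Psi_{i,j}}\le\theta^{ij}$ and $\norm{S_j}\le\theta^{j(j-1)/2}$. Moreover,
\begin{equation}\label{eq:antipode}
\sum_{j=0}^n\mu_{n-j,j}(1\otimes S_j)\Delta_{n-j,j}=0\qquad(n\ge1).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:euclid}, $\norm{\Delta_{i,j}\mu_{i,j}}$ is at most the Gaussian binomial coefficient $\binom{i+j}{i}_\theta\le C_\theta$. By naturality, $\Psi_{i,j}$ intertwines $P_i\otimes P_j$ with $P_j\otimes P_i$. Also $S_j$ commutes with $P_j$, since $S_jT_l=T_{j-l}S_j$. Hence the adjoints and norms of these two operators agree with the Euclidean ones.

The left side of \eqref{eq:antipode} is $\sum_J(-1)^{|J|}T_{\sigma_J}$. Here $J$ ranges over the subsets of $\{1,\dots,n\}$, and $\sigma_J$ moves the letters of $J$ to the end and reverses them. Adding or removing the letter $n$ does not change $\sigma_J$, so the terms cancel in pairs.
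\end{proof}

For $\xi=e_{i_1}\otimes\dots\otimes e_{i_n}$ put $a(\xi)=a_{i_1}\cdots a_{i_n}$, and extend linearly. In a representation on $\cK$, define $a^{(n)}\colon F_n\otimes\cK\to\cK$ by $\xi\otimes\zeta\mapsto a(\xi)\zeta$. The relations allow us to move all adjoints to the right. So every polynomial of degree at most $D$ can be written as
\begin{equation}\label{eq:normal}
z=\sum_{n+p\le D}a^{(n)}(f_{np}\otimes1)a^{(p)*},\qquad f_{np}\in B(F_p,F_n),
\end{equation}
with $f_{np}$ independent of the representation. The same holds in $\Pol(T)\odot B$, with $f_{np}\in B(F_p,F_n)\otimes B$.

\begin{lemma}\label{lem:symbol}
Let $z_{np}$ be the block of $(\pi_\cF\otimes\id)(z)$ from $F_p$ to $F_n$. Then
\begin{equation}\label{eq:symbol}
f_{np}=\sum_{j\le\min(n,p)}\mu_{n-j,j}\,(z_{n-j,p-j}\otimes S_j)\,\Delta_{p-j,j}.
\end{equation}
In particular $\norm{f_{np}}\le C\norm{(\pi_\cF\otimes\id)(z)}_{\min}$, and $\pi_\cF$ is injective on $\Pol(T)$.
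\end{lemma}

\begin{proof}
By linearity, it suffices to prove \eqref{eq:symbol} for $B=\C$. Let $\mu,\Delta,S,f$ denote the sums of their components. For linear maps of the algebraic Fock space, put $g*g'=\mu(g\otimes g')\Delta$. This product is associative with unit $P_\Omega$, and \eqref{eq:antipode} says that $1*S=P_\Omega$. In the Fock representation $a^{(n)}$ is concatenation, so $\pi_\cF(z)=f*1$. Thus $f=\pi_\cF(z)*S$, which is \eqref{eq:symbol}. The bound follows from Lemma \ref{lem:basic}.
\end{proof}

Next we bound $a^{(n)}$ in an arbitrary representation. We use Wick's formula (compare \cite{Kro00}) and the discrete Gronwall inequality: if $0\le u_n\le C(1+\sum_{j<n}\varepsilon_ju_j)$ for all $n$, with $\varepsilon_j\ge0$, then $u_n\le C\prod_j(1+C\varepsilon_j)$.

\begin{lemma}\label{lem:wick}
In every representation,
\begin{equation}\label{eq:wick}
a^{(n)*}a^{(p)}=\sum_{k\le\min(n,p)}(1_{F_n}\otimes a^{(p-k)})(\Lambda_k\otimes1)(1_{F_p}\otimes a^{(n-k)*}),
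\end{equation}
where $\Lambda_k=(\mu_{k,n-k}\otimes1)(1\otimes\Psi_{p-k,n-k})(\Delta_{k,p-k}\otimes1)$. Moreover, $\norm{a^{(n)}}\le C$ for all $n$.
\end{lemma}

\begin{proof}
The entries of both sides of \eqref{eq:wick} belong to $\Pol(T)$, so by Lemma \ref{lem:symbol} we may check it in the Fock representation. There the left side concatenates $\xi\in F_p$ with a word $\zeta$, and moves $n$ chosen letters to the front. If $k$ of them come from $\xi$, we can first move the chosen letters to the front of $\xi$ and of $\zeta$ separately, and then exchange the two middle blocks. No pair crosses twice, and we obtain the $k$-th term on the right.

By Lemma \ref{lem:basic}, $\norm{\Lambda_k}\le C_\theta\theta^{(n-k)(p-k)}$, and $\norm{\Lambda_0}\le\theta^{np}$. Taking $p=n\ge1$, the numbers $M_n=\norm{a^{(n)}}^2$ satisfy
\[
M_n\le\theta^{n^2}M_n+C_\theta\sum_{j<n}\theta^{j^2}M_j,\qquad M_0=1.
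\]
We absorb the first term into the left side and apply Gronwall's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:RD}]
Represent $\cW(T)\otimes_{\max}B$ faithfully on $\cK$. As $B$ commutes with the $a_i$, formula \eqref{eq:normal} holds with $f_{np}$ acting from $F_p\otimes\cK$ to $F_n\otimes\cK$. There are at most $(D+1)^2$ terms, so Lemmas \ref{lem:symbol} and \ref{lem:wick} give \eqref{eq:RD}.

Suppose now that $\norm{(\pi_\cF\otimes\id)(z)}_{\min}=r<1$. The powers $(z^*z)^m$ have degree at most $2mD$, so
\[
\norm z_{\max}^{2m}=\norm{(z^*z)^m}_{\max}\le C(2mD+1)^2r^{2m}\longrightarrow0.
\]
Hence $\norm z_{\max}<1$, and by homogeneity the two norms in \eqref{eq:RD} coincide. For $B=\C$ this is faithfulness, and for general $B$ it is nuclearity.
\end{proof}

\section{Proof of Theorem \ref{thm:PI} on pure infiniteness}\label{sec:PI}

We will compress a positive element to an invertible one using the operators $a(\xi)$. For this they must be bounded below, uniformly in the length of $\xi$. The case $n=1$ of the next lemma is due to Bo\.zejko \cite{Boz98}.

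\begin{lemma}\label{lem:lower}
We have $\norm{\mu_{n,p}^{-1}}\le C$ for all $n,p$. Thus there is $\delta>0$ such that $a(\xi)^*a(\xi)\ge\delta$ for every $n$ and every unit vector $\xi\in F_n$.
\end{lemma}

\begin{proof}
Consider the matrices $Q_n=P_n^{-1}$ and $R_j=-S_jQ_j$. Multiplying \eqref{eq:antipode} on the right by $Q_n$ gives $Q_n=\sum_{j\ge1}Q_{n-j}\otimes R_j$. Hence $Q_n$ is the sum of $R_{j_1}\otimes\dots\otimes R_{j_m}$ over all compositions $(j_1,\dots,j_m)$ of $n$. A composition of $n+p$ either has a break after the $n$-th letter or has a block straddling that place. Therefore, for $n,p\ge1$,
\[
Q_{n+p}=Q_n\otimes Q_p+\sum_{i=1}^n\sum_{j=1}^pQ_{n-i}\otimes R_{i+j}\otimes Q_{p-j}.
\]
Multiplying on the right by $P_n\otimes P_p$, we get
\[
\Delta_{n,p}^{-1}=\mu_{n,p}-\sum_{i=1}^n\sum_{j=1}^p\mu^{(3)}\,(1\otimes S_{i+j}\Delta_{i,j}^{-1}\otimes1)(\Delta_{n-i,i}\otimes\Delta_{j,p-j}),
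\]
where $\mu^{(3)}$ concatenates three factors. The term $(i,j)=(n,p)$ has norm at most $\theta\norm{\Delta_{n,p}^{-1}}$. So $L_N=\max\{\norm{\Delta_{n,p}^{-1}}:n,p\ge1,\ n+p=N\}$ satisfies
\[
(1-\theta)L_N\le C_\theta^{1/2}+C_\theta^2\sum_{2\le m<N}m\,\theta^{m(m-1)/2}L_m,
\]
and Gronwall's inequality bounds $L_N$.
\end{proof}

For $\eta\in F_p$, let $r(\eta)\xi=\xi\otimes\eta=a(\xi)\eta$ be the right creation operator, which is bounded by Lemma \ref{lem:basic}.

\begin{lemma}\label{lem:comm}
For every polynomial $z$ there is a constant $C_z$ such that
\[
\norm{z\,a(\xi)-a(z\xi)}\le C_z\theta^n\norm\xi\qquad(\xi\in F_n).
\]
Consequently, $[z,r(\eta)]$ and $[z,r(\eta)^*]$ have norm $O(\theta^n)$ on $F_n$.
\end{lemma}

\begin{proof}
For $z=a_i$ the left side vanishes. For $z=a_i^*$, apply \eqref{eq:wick} to $a^{(1)*}a^{(n)}$. The term $k=1$ gives $a(a_i^*\xi)$, and the term $k=0$ has norm at most $C\theta^n$. The general case follows by induction on the degree. Applying the estimate to the vector $\eta$ bounds $[z,r(\eta)]$, and taking adjoints bounds the other commutator.
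\end{proof}

Say that a polynomial has \emph{weight} $k$ if it maps each $F_n$ into $F_{n+k}$. The following averaging statement removes the terms of nonzero weight.

\begin{proposition}\label{prop:average}
Let $y$ be a polynomial of weight $k\ne0$, and let $w_n$ be a uniformly distributed unit vector in $F_n$. Then $\mathbb{E}\norm{a(w_n)^*\,y\,a(w_n)}\to0$.
\end{proposition}

\begin{proof}
Taking adjoints, we may assume that $k>0$. By Lemma \ref{lem:comm}, it suffices to consider $Z_n=a(w_n)^*a(yw_n)$.

We first treat the matrix coefficients. Fix $\eta\in F_p$ and $\eta'\in F_{p+k}$, and put $X=r(\eta')^*r(\eta)$. Then $\ip{Z_n\eta,\eta'}=\ip{Xyw_n,w_n}$. Let $t_n$ be the normalized trace of $Xy$ on $F_n$. We have $\operatorname{Tr}_{F_n}(Xy)=\operatorname{Tr}_{F_{n+k}}(yX)$ and $\dim F_n=d^n$. So Lemma \ref{lem:comm} gives
\[
t_{n+k}=d^{-k}t_n+O(\theta^n).
\]
Since $d^{-k}<1$, it follows that $t_n\to0$. The second moment formula for a uniform unit vector now yields
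\[
\mathbb{E}\,|\ip{Xyw_n,w_n}|^2\le|t_n|^2+d^{-n}\norm{Xy}^2\longrightarrow0.
\]

To pass to the operator norm, use \eqref{eq:wick} to write
\[
Z_n=\sum_{j\le n}a^{(j+k)}(f_j^{(n)}\otimes1)a^{(j)*},\qquad\norm{f_j^{(n)}}\le C_\theta\theta^{j(j+k)}\norm y.
\]
By \eqref{eq:symbol}, $f_j^{(n)}$ is a fixed linear function of finitely many matrix coefficients of $Z_n$. Thus $\mathbb{E}\|f_j^{(n)}\|\to0$ for each $j$. Since $\norm{Z_n}\le C\sum_j\|f_j^{(n)}\|$ by Lemma \ref{lem:wick}, dominated convergence finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:PI}]
By Lemma \ref{lem:lower}, the row $a\colon H\otimes\cF\to\cF$ is bounded below with range $\Omega^\perp$. The entries $v_i$ of $a(a^*a)^{-1/2}$ are the required isometries. As $P_\Omega\in\cW(T)$ and $\Omega$ is cyclic, $\K\subset\cW(T)$.

Let $z\in\cW(T)$ be positive and not compact. It suffices to find $u\in\cW(T)$ with $u^*zu$ invertible. Averaging over the circle action $a_i\mapsto e^{\mathrm{i}s}a_i$ gives a conditional expectation $E$, which keeps the diagonal blocks. The induced expectation on $\cW(T)/\K$ is faithful, so we may normalize $\limsup_n\norm{E(z)|_{F_n}}=1$.

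Choose a self-adjoint polynomial $y$ with $\norm{z-y}\le1/8$. For infinitely many $n$, the polynomial $E(y)$ has a unit eigenvector $\xi\in F_n$ with eigenvalue at least $3/4$. Put $y'=a(\xi)^*(y-E(y))a(\xi)$. If $n$ is large enough, Lemmas \ref{lem:lower} and \ref{lem:comm} give
\[
a(\xi)^*z\,a(\xi)\ge\tfrac58\,a(\xi)^*a(\xi)-O(\theta^n)+y'\ge\tfrac{\delta}{2}+y'.
\]
Fix such a $\xi$. Since $y'$ is a finite sum of polynomials of nonzero weight, Proposition \ref{prop:average} provides a unit vector $w$ in some $F_m$ with $\norm{a(w)^*y'a(w)}\le\delta^2/4$. Then $u=a(\xi)a(w)$ satisfies $u^*zu\ge\delta^2/4$.
\end{proof}

\begin{remark}\label{rem:infinite}
For scalar $q\in(-1,1)$ and countably many generators, the universal $\mathrm{C}^*$-algebra is $\cO_\infty$. Indeed, the Fock representation contains the one for the first $d$ generators. By Theorem \ref{thm:RD} it is faithful, and the algebra is the closure of the union of its finitely generated versions. By Theorems \ref{thm:RD} and \ref{thm:KK}, it is nuclear, satisfies the UCT and has the $K$-theory of $\C$.

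It remains to check pure infiniteness. Let $z\ge0$ be nonzero. After replacing $z$ by $b^*zb$ for a polynomial $b$, we may assume $\ip{z\Omega,\Omega}=1$. Choose a self-adjoint polynomial $y$ in $a_1,\dots,a_d$ with $\norm{z-y}\le1/8$, and let $u=a(\xi)$, where $\xi$ is the normalization of $e_{d+1}^{\otimes n}$. Then $a_i^*u=q^nua_i^*$ for $i\le d$. Writing $y$ in normal order, we get $u^*yu=\ip{y\Omega,\Omega}u^*u+O(|q|^n)$. By Lemma \ref{lem:lower}, $u^*zu$ is invertible for large $n$, and \cite{Phi00} applies.
\end{remark}

\section{Proof of Theorem \ref{thm:KK} on $K$-theory}\label{sec:KK}

Write $\cW=\cW(T)$. We will deform $\pi_\cF\otimes1\colon\cW\to B(\cF)\otimes_{\min}\cW$ by compact perturbations until the identity map of $\cW$ splits off. A second deformation makes the complementary summand scalar. The two are the cases $k=0$ and $k=1$ of one construction.

Let $k\in\{0,1\}$ and $\cE_k=\cF\otimes H^{\otimes k}$, and call $F_n\otimes H^{\otimes k}$ its \emph{level} $n$. On this level, define
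\begin{align*}
\ell&\colon H\otimes\cE_k\to\cE_k,&\ell&=\mu_{1,n}\otimes1,\\
\Psi&\colon H\otimes\cE_k\to\cE_k\otimes H,&\Psi&=(1\otimes\Psi_{1,k})(\Psi_{1,n}\otimes1),\\
\rho&\colon\cE_k\otimes H\to\cE_k,&\rho&=(\mu_{n,1}\otimes1)(1\otimes\Psi_{k,1}).
\end{align*}
These operators are bounded, and $\Psi$ is compact because its norm on level $n$ is at most $\theta^{n+k}$. For $t\in[0,1]$, put
\[
\lambda=\ell-t^2\rho\Psi.
\]
As a map into level $n$, the operator $\lambda$ has matrix $1-t^2\gamma_n$, where $\gamma_n$ is a product of $n-1+2k$ of the $T_i$. On level $n$, with $N=n+k$, the matrix of its adjoint is
\begin{equation}\label{eq:lambda}
\lambda^*=\sum_{i=1}^n\Bigl(T_1\cdots T_{i-1}-t^2(T_1\cdots T_{N-1})(T_{N-1}\cdots T_i)\Bigr),
\end{equation}
where empty products are $1$. Separating the term $i=1$ gives
\begin{equation}\label{eq:deformed}
\lambda^*\ell=1-t^2\Psi^*\Psi+(1\otimes\ell)\,T_1\,(1\otimes\lambda^*).
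\end{equation}

We look for an inner product in which $\lambda^*$ is the adjoint of $\ell$. Define a level-preserving map $G=\bigoplus_nG_n$ by $G_0=1$ and
\begin{equation}\label{eq:G}
G\ell=\lambda(1\otimes G),\qquad\text{that is,}\qquad G_n=(1-t^2\gamma_n)(1\otimes G_{n-1}).
\end{equation}
For $k=0$, the first factor in this product is the scalar $G_1=1-t^2$. Let $\widetilde G$ be obtained by omitting this factor, and let $\widetilde G=G$ for $k=1$.

\begin{lemma}\label{lem:G}
The operator $G$ is self-adjoint. The operator $\widetilde G$ is positive and invertible, and is norm continuous in $t\in[0,1]$.
\end{lemma}

\begin{proof}
Suppose that $G$ is self-adjoint on the levels below $n$. There \eqref{eq:G} gives $\ell^*G=(1\otimes G)\lambda^*$. Using the adjoint of \eqref{eq:deformed}, we find
\begin{align*}
\ell^*G_n\ell&=\ell^*\lambda(1\otimes G_{n-1})\\
&=(1-t^2\Psi^*\Psi)(1\otimes G_{n-1})+(1\otimes\lambda)(T\otimes G_{n-2})(1\otimes\lambda^*),
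\end{align*}
where the last term is absent for $n=1$. By naturality $\Psi^*\Psi$ commutes with $1\otimes G_{n-1}$, so the right side is self-adjoint. As $\ell$ maps onto level $n$, the operator $G_n$ is self-adjoint. So is $\widetilde G_n$, by continuity when $t=1$.

The factors of $\widetilde G_n$ differ from $1$ in Euclidean norm by at most $\theta^j$, for distinct $j\ge1$. Hence $\|\widetilde G_n^{\pm1}\|_e\le C_\theta$, and $\widetilde G_n$ is Lipschitz in $t$ for $\norm\cdot_e$, uniformly in $n$. By \eqref{eq:euclid} the same holds in the twisted norm. Positivity follows by continuity from $\widetilde G=1$ at $t=0$.
\end{proof}

For $t<1$, put $\nu_t=G^{1/2}\ell(1\otimes G^{-1/2})$. This equals $\widetilde G^{1/2}\ell(1\otimes\widetilde G^{-1/2})$, except for an additional factor $\sqrt{1-t^2}$ on level $0$ when $k=0$. So $\nu_t$ extends norm continuously to $t=1$. Since $\lambda-\ell$ is compact, \eqref{eq:G} shows that $\widetilde G$ commutes with the entries of $\ell$ modulo $\K$. The same is then true of $\widetilde G^{1/2}$, so $\nu_t-\ell$ is compact.

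Represent $\cW$ faithfully on $\cK$, with generating row $a$, and put
\[
\kappa=(1\otimes a)(\Psi\otimes1)\colon H\otimes\cE_k\otimes\cK\to\cE_k\otimes\cK.
\]
Its entries lie in $\K\otimes\cW$. By naturality, they commute with $G$ and $\widetilde G$. We suppress the identity of $\cK$ from the notation.

\begin{proposition}\label{prop:path}
For $t\in[0,1]$, the row $\nu_t+t\kappa$ satisfies \eqref{eq:rel}. It therefore defines a point-norm continuous path of unital $*$-homomorphisms
\[
\pi_t^k\colon\cW\to B(\cE_k)\otimes_{\min}\cW,
\]
which is constant modulo $\K\otimes\cW$.
\end{proposition}

\begin{proof}
By continuity we may assume $t<1$. Put $b=\ell+t\kappa$ and $b^\dagger=\lambda^*+t\kappa^*$. Then
\[
\nu_t+t\kappa=G^{1/2}\,b\,(1\otimes G^{-1/2}),\qquad(\nu_t+t\kappa)^*=(1\otimes G^{1/2})\,b^\dagger\,G^{-1/2},
\]
by \eqref{eq:G} and Lemma \ref{lem:G}. So we must show that $b^\dagger b=1+(1\otimes b)T_1(1\otimes b^\dagger)$. This follows by combining \eqref{eq:deformed} with the identities
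\begin{align*}
\lambda^*\kappa&=(1\otimes\kappa)\,T_1\,(1\otimes\lambda^*),\\
\kappa^*\ell&=(1\otimes\ell)\,T_1\,(1\otimes\kappa^*),\\
\kappa^*\kappa&=\Psi^*\Psi+(1\otimes\kappa)\,T_1\,(1\otimes\kappa^*),
\end{align*}
since the two terms $t^2\Psi^*\Psi$ cancel. The first identity holds by naturality, because $\lambda^*$ is a polynomial in the $T_i$ and $\Psi_{1,N}=(1\otimes\Psi_{1,N-1})T_1$ as matrices. The second is the adjoint of the first at $t=0$. For the third, substitute \eqref{eq:rel} for $a^*a$. On a level with $N$ letters, it remains to see that
\[
T_1\cdots T_N\,T_{N+1}\,T_N\cdots T_1=T_{N+1}\cdots T_2\,T_1\,T_2\cdots T_{N+1}.
\]
Both sides are reduced words for the transposition of $1$ and $N+2$.
\end{proof}

At $t=0$ we have $\pi_0^k=\pi_\cF\otimes1\otimes1$. The two paths fit together at the other endpoint.

\begin{lemma}\label{lem:glue}
There is a unitary $U\colon\cE_1\to\cF\ominus\C\Omega$ such that
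\[
\pi_1^0=\id_\cW\oplus U\pi_1^1(\,\cdot\,)U^*,
\]
where the first summand acts on $\C\Omega\otimes\cK$.
\end{lemma}

\begin{proof}
Take $t=1$, and indicate $k$ by a superscript. The row $\nu_1^0$ vanishes on $H\otimes\Omega$ and has range orthogonal to $\Omega$. The row $\kappa^0$ preserves the levels and equals $a$ on level $0$. Hence $\id_\cW$ splits off.

Put $U=(\widetilde G^0)^{1/2}\mu\,(G^1)^{-1/2}$, where $\mu\colon\cF\otimes H\to\cF\ominus\C\Omega$ is concatenation. The map $\mu$ is bijective on each level and intertwines the two versions of $\ell$ and of $\kappa$. So $U$ intertwines the two rows. It is unitary provided that the Gram matrices
\[
P_N\widetilde G_N^0\qquad\text{and}\qquad(P_{N-1}\otimes1)G_{N-1}^1
\]
agree for all $N\ge1$. Both equal $1$ for $N=1$. For $N\ge2$, the identity $\ell^*\widetilde G=(1\otimes\widetilde G)\lambda^*$ shows that each satisfies the recursion $\Gamma_N=(1\otimes\Gamma_{N-1})D_N$, where $D_N$ is the matrix \eqref{eq:lambda} on $N$ letters. For $k=0$ and $t=1$, the term $i=N$ of \eqref{eq:lambda} vanishes. Thus $D_N$ is the same for $k=0$ and $k=1$.
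\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:KK}]
Put $\Pi_s=\pi_s^0$ for $s\in[0,1]$, and $\Pi_s=\id\oplus U\pi_{2-s}^1(\,\cdot\,)U^*$ for $s\in[1,2]$. By Proposition \ref{prop:path} and Lemma \ref{lem:glue}, this is a continuous path of $*$-homomorphisms on $\cW$, constant modulo $\K\otimes\cW$. Its endpoints are
\[
\Pi_0=\pi_\cF\otimes1,\qquad\Pi_2=\id\oplus(\sigma\otimes1),
\]
where $\sigma=U(\pi_\cF\otimes1_H)U^*$ is a unital representation on $\cF\ominus\C\Omega$. We extend $\sigma$ by zero on $\Omega$.

In both cases of the theorem, we claim that
\begin{equation}\label{eq:restrict}
\Pi_s(z)-\Pi_0(z)\in\K\otimes B\qquad(z\in B).
\end{equation}
For $B=\cW$ this has been shown. If $B$ is a mixed $q$-Gaussian algebra, then $B\subset\cW$ by Theorem \ref{thm:RD}. In this case the $i$-th entry of $\kappa$ is $Y_i\otimes a_i$, where $Y_i$ multiplies $e_{j_1}\otimes\dots\otimes e_{j_N}$ by $q_{ij_1}\cdots q_{ij_N}$. The operator $Y_i$ is compact and self-adjoint. So
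\[
\pi_t^k(x_i)=(\nu_{t,i}+\nu_{t,i}^*)\otimes1+t\,Y_i\otimes x_i,
\]
where $\nu_{t,i}$ is the $i$-th entry of $\nu_t$. This proves \eqref{eq:restrict} for the generators, and hence for all $z\in B$.

We now use Cuntz's picture of $KK$-theory, in which a pair of $*$-homomorphisms to the multiplier algebra of $\K\otimes B$ with difference in $\K\otimes B$ defines a class \cite[\S17.6]{Bla98}. By \eqref{eq:restrict} at $s=2$, the difference $\pi_\cF-\sigma$ is compact on $B$. Let $\beta=[\pi_\cF,\sigma]\in KK(B,\C)$, and let $\iota\colon\C\to B$ be the unit map. The path $(\Pi_s,\Pi_0)$ is a homotopy from a degenerate pair, so in $KK(B,B)$,
\[
0=[\Pi_2,\Pi_0]=[\Pi_2,\sigma\otimes1]+[\sigma\otimes1,\pi_\cF\otimes1]=[\id_B]-\beta\otimes_\C[\iota].
\]
On the other hand, $\pi_\cF(1)-\sigma(1)=P_\Omega$ has rank one, so $[\iota]\otimes_B\beta=1$. Thus $\beta$ is inverse to $[\iota]$.
\end{proof}

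\begin{remark}\label{rem:AW}
For scalar $q$, let $Y$ be multiplication by $q^N$ on words with $N$ letters. The entry of $\kappa$ at any $h\in H$ is then $Y\otimes a(h)$. So \eqref{eq:restrict} holds for the unital algebra generated by $\{a(h)+a(h)^*:h\in H_0\}$, for every real subspace $H_0\subset H$. In particular, $q$-Araki--Woods $\mathrm{C}^*$-algebras over finite-dimensional spaces are also $KK$-equivalent to $\C$.
\end{remark}

\end{document}
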